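\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bsigma}{\bm{\sigma}}
\newcommand{\brho}{\bm{\rho}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bmm}{\bm{m}}
\newcommand{\bG}{\bm{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\rd}{\mathrm{rd}}
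\newcommand{\sph}{\mathrm{sph}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{The exact shattering threshold of the Ising $p$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $p\ge3$, we prove that the Gibbs measure of the Ising pure $p$-spin model is shattered on the whole interval $(\beta_d,\beta_c)$, where $\beta_d$ is the dynamical threshold predicted by the replica method and $\beta_c$ is the static one. We also prove that it is not shattered for $\beta\le\beta_d$. The same dichotomy holds within the replica-symmetric phase of every Ising mixture. Along the way we show that $\beta_d$ is the point at which stationary Glauber dynamics stops decorrelating, and that in the shattered phase Lipschitz algorithms can only return exponentially rare configurations. For spherical models we prove shattering on the whole predicted interval.
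\end{abstract}

\section{Introduction and main results}

Fix $\gamma_2,\dots,\gamma_P\ge0$, not all zero, and let $\bG=(g_{i_1,\dots,i_k})$ be an array of independent standard Gaussians. The mixed $p$-spin Hamiltonian with mixture $\xi(x)=\sum_{k=2}^P\gamma_k^2x^k$ is
\[
H_N(\bsigma)=\sum_{k=2}^P\frac{\gamma_k}{N^{(k-1)/2}}\sum_{1\le i_1,\dots,i_k\le N}g_{i_1,\dots,i_k}\sigma_{i_1}\cdots\sigma_{i_k},\qquad \bsigma\in\Sigma_N=\{-1,+1\}^N .
\]
Its covariance is $N\xi(R(\bsigma,\bsigma'))$, where $R(\bsigma,\bsigma')=\langle\bsigma,\bsigma'\rangle/N$ is the overlap. We write $d=(1-R)/2$ for the normalized Hamming distance, $B(\bx,r)$ for its closed balls, and $\mu_0$ for the uniform probability measure on $\Sigma_N$. For $\beta>0$, the Gibbs measure is
\[
\mu_{\beta,\bG}(\rmd\bsigma)=Z_N^{-1}e^{\beta H_N(\bsigma)}\mu_0(\rmd\bsigma),\qquad Z_N=\int e^{\beta H_N}\rmd\mu_0 .
\]
The static threshold $\beta_c$ is the right endpoint of the interval on which $\frac1N\E\log Z_N\to\beta^2\xi(1)/2$. Statistical physics \cite{KT,MR,FLPR} predicts an earlier, dynamical transition. With $Z\sim N(0,1)$, set
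\[
\phi(\lambda)=\E\tanh(\lambda+\sqrt\lambda Z),\qquad F_\beta(q)=\phi\big(\beta^2\xi'(q)\big).
\]
The predicted location of this transition is
\begin{equation}\label{eq:betad}
\beta_d=\inf\big\{\beta>0:\ F_\beta(q)=q\text{ for some }q\in(0,1]\big\}.
\end{equation}
By \eqref{eq:phi} below, this agrees with the formula quoted in \cite{A}. The conjecture is that the Gibbs measure breaks into exponentially many separated clusters for $\beta_d<\beta<\beta_c$, and not earlier.

\paragraph{The shattering threshold.}
We call the model \emph{$(r,s)$-shattered} at $\beta$ if there is $c>0$ such that, for all large $N$, there are $\bG$-measurable sets $\cC_1,\dots,\cC_m\subset\Sigma_N$ satisfying:
\begin{enumerate}
\item Localization: each $\cC_i$ is contained in a ball $B(\bx_i,r)$.
\item Separation: $d(\cC_i,\cC_j)\ge s$ for all $i\ne j$.
\item Small mass: $\E\max_i\mu_{\beta,\bG}(\cC_i)\le e^{-cN}$.
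\item Coverage: $\E\mu_{\beta,\bG}(\bigcup_i\cC_i)\ge1-e^{-cN}$.
\end{enumerate}
The model is \emph{shattered} if this holds for some $r<1/2$ and $s>0$. Condition 1 bounds the diameters by $2r$, and it holds whenever the diameters are at most $r$.

For the pure model $\xi(x)=x^p$ with $p$ large, Gamarnik, Jagannath and K{\i}z{\i}lda\u{g} \cite{GJK} proved shattering for fixed $\beta\in(\sqrt{\log2},\sqrt{2\log2})$. El Alaoui \cite{A} extended this to
\[
(1+\eps)\sqrt{(2\log p)/p}\le\beta\le(1-\eps)\sqrt{2\log2},\qquad p\ge p_0(\eps),
\]
which matches $\beta_d$ and $\beta_c$ to first order as $p\to\infty$. For mixed models, Auffinger, El Alaoui and Sellke \cite{AES} showed that a discontinuous static transition forces the existence of an intermediate shattered phase. We determine exactly where this phase begins, for every $p$.

\begin{theorem}\label{thm:pure}
Let $\xi(x)=x^p$ with $p\ge3$. Then $\beta_d<\beta_c$, and the following hold.
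\begin{enumerate}
\item[(a)] For every $\beta\in(\beta_d,\beta_c)$ the model is $(r,s)$-shattered with
\[
2r<\frac1{p-1},\qquad s=\frac14\Big(1-(\beta_d/\beta)^{2/(p-1)}\Big).
\]
\item[(b)] For $\beta\le\beta_d$ the model is not shattered.
\item[(c)] For each $\eps>0$ there are $\delta>0$ and $p_0$ such that, if $p\ge p_0$ and $(1+\eps)\sqrt{(2\log p)/p}\le\beta<\beta_c$, the model is $(r,s)$-shattered with $2r=p^{-1-\delta}$ and $s=\delta/(3p)$.
\end{enumerate}
\end{theorem}

Since $2r<1/2$ in (a), the threshold is the same if one asks for diameters below $1/2$ in place of condition 1. Part (c) contains the shattering theorem of \cite{A} and continues it up to $\beta_c$. Theorem~\ref{thm:pure} follows from a statement about arbitrary mixtures.

\begin{theorem}\label{thm:mixed}
Let $\xi$ be any mixture and let $\beta<\beta_c$. The model is shattered if and only if $\beta>\beta_d$. Moreover, if $0<a<b<1$ and $F_\beta(q)>q$ for all $q\in[a,b]$, then it is $\big(\frac{1-b}2,\frac{b-a}2\big)$-shattered.
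\end{theorem}

For $\beta<\beta_d$ we prove more: conditions 1 and 2 are incompatible even with coverage $1-o_N(1)$. The proof of this converse does use condition 1. Also, close to $\beta_d$ the separation we obtain is smaller than our bound on the diameter, in contrast with the regime of part (c). We make no claim about $\beta\ge\beta_c$.

On the sphere, shattering in this sense was proved for large $p$ by El Alaoui, Montanari and Sellke \cite{AMS}, and for $\beta>2.342\ldots$ and large $p$ in \cite{A}, whereas the predicted threshold tends to $\sqrt e$. Section~\ref{sec:sphere} reaches the predicted threshold for every $p\ge3$. A different notion of shattering, based on bands around critical points, is studied in \cite{BJ,Kim}.

\paragraph{The dynamical transition.}
In Glauber dynamics, each spin is resampled at rate one from its conditional law given the others. Let $(\bsigma_t)_{t\ge0}$ be this process started from $\bsigma_0\sim\mu_{\beta,\bG}$, and let $C_N(t)=\E R(\bsigma_0,\bsigma_t)$. The threshold $\beta_d$ was originally introduced as the point where this correlation function develops a plateau. The next theorem confirms this prediction, and it is the source of the converse above.

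\begin{theorem}\label{thm:dyn}
Let $\xi$ be any mixture, let $\beta<\beta_c$, and let $\bar q$ be the largest fixed point of $F_\beta$ in $[0,1]$. Then
\begin{equation}\label{eq:dynupper}
\lim_{t\to\infty}\limsup_{N\to\infty}\E\big(|R(\bsigma_0,\bsigma_t)|-\bar q\big)_+=0 .
\end{equation}
In particular, $\lim_{t\to\infty}\limsup_{N\to\infty}C_N(t)=0$ for $\beta<\beta_d$. If $\beta>\beta_d$, then $F_\beta(b)>b$ for some $b\in(0,1)$, and for every such $b$ there is $c>0$ with $\liminf_{N}C_N(e^{cN})\ge b^2$.
\end{theorem}

This is a statement about the equilibrium start. From a worst-case start and for large $p$, mixing is exponentially slow already for $\beta>C(\log p)/p$ \cite{KW}. For related results on equilibrium dynamics, see \cite{MS} for diluted models and \cite{AMS,DS} for spherical ones.

\paragraph{Rarity of the outputs of Lipschitz algorithms.}
An algorithm is a map $\mA$ from disorder arrays to $\R^N$, and its Lipschitz constant refers to the Euclidean norms. Above the threshold for his soft overlap gap property, El Alaoui \cite{A} showed that Lipschitz algorithms that reach the typical energy with high enough probability must land in an exponentially rare set. We obtain this conclusion throughout the shattered phase, with no assumption on the success probability.

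\begin{theorem}\label{thm:rare}
Let $\beta\in(\beta_d,\beta_c)$ and $L>0$. There are $c>0$ and sets $E(\bG)\subset\Sigma_N$ such that, for all large $N$, $\E\mu_{\beta,\bG}(E(\bG))\le e^{-cN}$ and every $L$-Lipschitz algorithm satisfies
\[
\P\big(\mA(\bG)\in\Sigma_N\setminus E(\bG)\big)\le e^{-cN}.
\]
\end{theorem}

\paragraph{A free energy barrier.}
The argument of \cite{A} finds an annulus around a typical sample that contains no point of typical energy. We ask only that the annulus have much less Gibbs mass than the ball it surrounds. This is a barrier in the Franz--Parisi potential \cite{FP}. Deriving shattering from such a barrier, through a planted model as in \cite{ACO}, is the approach of \cite{AMS,AES}. The link between $\beta_d$ and the metastable state of the planted model is well known in physics \cite{KZ}.

There are two new steps. The first is an exact evaluation of the Franz--Parisi potential at the metastable overlap. After the planted term is linearized there, one obtains a spin glass in an external field, which we prove is replica symmetric (Lemma~\ref{lem:RS}). At all other overlaps an upper bound is enough. The second step is a cavity argument for slowly varying functions, which proves \eqref{eq:dynupper} without solving the dynamical mean-field equations (Section~\ref{sec:dyn}).

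\section{Preliminaries}\label{sec:prelim}

An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-cN}$ for some $c>0$ and all large $N$. We drop $\beta$ and $\bG$ from the notation when they are fixed.

\paragraph{The scalar channel.}
Let $Y_\lambda=\lambda+\sqrt\lambda Z$. A Gaussian change of measure gives
\begin{equation}\label{eq:even}
\E f(Y_\lambda)=e^{-\lambda/2}\E\big[f(\sqrt\lambda Z)\cosh(\sqrt\lambda Z)\big]\qquad\text{for even }f,
\end{equation}
and the same formula with $\sinh$ in place of $\cosh$ for odd $f$. Hence $\E f(Y_\lambda)=\E[f(Y_\lambda)\tanh Y_\lambda]$ for odd $f$, and
\begin{equation}\label{eq:phi}
\phi(\lambda)=\E\tanh^2Y_\lambda=e^{-\lambda/2}\E\frac{\sinh^2(\sqrt\lambda Z)}{\cosh(\sqrt\lambda Z)},\qquad 0<1-\phi(\lambda)\le\E\sech Y_\lambda=e^{-\lambda/2}.
\end{equation}
From $\frac{\rmd}{\rmd\lambda}\E f(Y_\lambda)=\E(f'+\frac12f'')(Y_\lambda)$ we get
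\[
\phi'(\lambda)=\E\sech^4Y_\lambda\in(0,1],\qquad \frac{\rmd}{\rmd\lambda}\E\log\cosh Y_\lambda=\frac{1+\phi(\lambda)}2 .
\]
Put $\lambda_q=\beta^2\xi'(q)$ and $\zeta(q)=\beta^2\xi''(q)$, and define on $[0,1]$ the potential
\begin{equation}\label{eq:Psi}
\Psi(q)=\Psi_\beta(q)=\E\log\cosh Y_{\lambda_q}-\frac{1+q}2\lambda_q+\frac{\beta^2}2\xi(q).
\end{equation}
Then
\begin{equation}\label{eq:Psiprime}
\Psi(0)=0,\qquad\Psi'(q)=\tfrac12\zeta(q)\big(F(q)-q\big),\qquad\Psi'(1)<0 .
\end{equation}
For $q>0$, $F_\beta(q)$ is continuous and strictly increasing in $\beta$, and $F_\beta(1)<1$. Therefore
\begin{equation}\label{eq:above}
\beta>\beta_d\quad\Longleftrightarrow\quad F_\beta(q)>q\ \text{ for some }q\in(0,1).
\end{equation}

\paragraph{The Parisi formula.}
Let $M(\bsigma)=R(\one,\bsigma)$ and $Z_N(h)=\int e^{\beta H_N+NhM}\rmd\mu_0$. We use the Parisi formula \cite{Tal,Pan} in the stochastic control form of Auffinger and Chen \cite{AC}. It states that $\frac1N\E\log Z_N(h)\to\mathsf P(h)=\inf_\alpha\cP_h(\alpha)$, where $\alpha$ ranges over the distribution functions of probability measures on $[0,1]$, and
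\begin{equation}\label{eq:parisi}
\cP_h(\alpha)=\sup_u\E\Big[\log\cosh\Big(h+\int_0^1\alpha\zeta u\,\rmd t+\int_0^1\sqrt\zeta\,\rmd W\Big)-\frac12\int_0^1\alpha(t)\zeta(t)(u_t^2+t)\,\rmd t\Big].
\end{equation}
Here $W$ is a standard Brownian motion and $u$ ranges over progressively measurable processes with $|u|\le1$. By Gaussian concentration, $|\frac1N\log Z_N(h)-\mathsf P(h)|\le\eps$ w.o.p.\ for each fixed $h$ and $\eps>0$. The choice $\alpha=\one_{[q,1]}$ gives the replica-symmetric bound
\begin{equation}\label{eq:RSbound}
\mathsf P(h)\le\RS(h,q):=\E\log\cosh\big(h+\sqrt{\lambda_q}Z\big)+\frac{\beta^2}2\big(\xi(1)-\xi(q)-(1-q)\xi'(q)\big).
\end{equation}
Comparing with \eqref{eq:Psi}, we see that
\begin{equation}\label{eq:identity}
\beta^2\xi(q)+\RS(\lambda_q,q)-q\lambda_q=\frac{\beta^2}2\xi(1)+\Psi(q).
\end{equation}

\paragraph{The planted model.}
For $\tau\in[0,1]$ let $\bG_\tau=(1-\tau)\bG+\sqrt{2\tau-\tau^2}\,\bG'$, with $\bG'$ an independent standard Gaussian array. We consider two laws for $(\bG,\bG_\tau,\bsigma)$. Under $\nu_{\rd}$, the array $\bG$ is standard Gaussian and $\bsigma\sim\mu_{\beta,\bG}$. Under $\nu_{\pl}$, we draw $\bsigma\sim\mu_0$ and shift the mean of $g_{i_1,\dots,i_k}$ to $\beta\gamma_kN^{-(k-1)/2}\sigma_{i_1}\cdots\sigma_{i_k}$. Thus, under $\nu_{\pl}$,
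\begin{equation}\label{eq:planted}
H_N(\bsigma';\bG_\tau)=(1-\tau)\beta N\xi\big(R(\bsigma,\bsigma')\big)+\tilde H_N(\bsigma'),
\end{equation}
where $\tilde H_N$ is a centered Hamiltonian with mixture $\xi$, independent of $\bsigma$. The following transfer principle is from \cite{AMS}; see also \cite{A}.

\begin{lemma}\label{lem:contig}
If $\beta<\beta_c$, an event that holds w.o.p.\ under $\nu_{\pl}$ holds w.o.p.\ under $\nu_{\rd}$.
\end{lemma}
\begin{proof}
The density $\rmd\nu_{\pl}/\rmd\nu_{\rd}$ equals $Z_Ne^{-N\beta^2\xi(1)/2}$. For any event $A$ and $\eps>0$ we therefore have
\[
\nu_{\rd}(A)\le e^{\eps N}\nu_{\pl}(A)+\P\big(\tfrac1N\log Z_N\le\beta^2\xi(1)/2-\eps\big).
\]
The last term is exponentially small. Take $\eps$ below the decay rate of $\nu_{\pl}(A)$.
\end{proof}

\section{The free energy profile around a typical point}\label{sec:local}

Call $q\in[0,1)$ a \emph{peak} if $F(q)=q$ and $\Psi(t)\le\Psi(q)$ for all $t\in[q,1]$. A peak need not be a global maximizer of $\Psi$, and the ones that produce shattering are not.

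\begin{lemma}\label{lem:RS}
For any $\beta>0$ and any peak $q$, we have $\mathsf P(\lambda_q)=\RS(\lambda_q,q)$.
\end{lemma}
\begin{proof}
We derive the first-order optimality condition for $\alpha_0=\one_{[q,1]}$ (compare \cite{JT}) and then verify it. Put $h=\lambda_q$ and let
\[
\rmd X_t=\alpha_0(t)\zeta(t)\tanh X_t\,\rmd t+\sqrt{\zeta(t)}\,\rmd W_t,\qquad X_0=h .
\]
Set $u_t=\E[\tanh X_1\mid (W_v)_{v\le t}]$ and $\Gamma(t)=\E u_t^2$. By It\^o's formula, on $[q,1]$ the process $\tanh X_t$ is a martingale, so that $u_t=\tanh X_t$ there, and $\log\cosh X_t$ has drift $\frac12\zeta(t)(1+u_t^2)$. It follows that for $\alpha=\alpha_0$ this control has value $\RS(h,q)$ in \eqref{eq:parisi}.

Use the same control for an arbitrary $\alpha$. The argument of $\log\cosh$ becomes $X_1+\int_0^1(\alpha-\alpha_0)\zeta u\,\rmd t$. Since $\log\cosh(X_1+y)\ge\log\cosh X_1+yu_1$ and $\E u_1u_t=\Gamma(t)$, we obtain
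\begin{equation}\label{eq:firstorder}
\cP_h(\alpha)-\RS(h,q)\ge\frac12\int_0^1\big(\alpha(t)-\alpha_0(t)\big)\zeta(t)\big(\Gamma(t)-t\big)\rmd t .
\end{equation}
We show that $[q,1]$ and $[0,q)$ each contribute a nonnegative amount.

Let $t\ge q$ and $v=\lambda_t-\lambda_q$. By Girsanov's theorem,
\[
\E[\tanh^2X_t\mid X_q=x]=\frac{e^{-v/2}}{\cosh x}\,\E\big[(\tanh^2\cdot\cosh)(x+\sqrt vZ)\big].
\]
This is an even function of $x$, and $X_q$ has the law of $Y_{\lambda_q}$. Hence \eqref{eq:even} and \eqref{eq:phi} give $\Gamma(t)=\phi(\lambda_t)=F(t)$. By \eqref{eq:Psiprime} and Fubini's theorem, the contribution of $[q,1]$ is
\[
-\int_q^1(1-\alpha(t))\Psi'(t)\,\rmd t=\int_{(q,1]}\big(\Psi(q)-\Psi(t)\big)\,\rmd\alpha(t)\ge0 .
\]

Now suppose $q>0$ and $t\le q$. Let $(a_j)$ be the coefficients of $z\mapsto\tanh(h+\sqrt{\lambda_q}z)$ in the orthonormal Hermite basis. Then
\[
\Gamma(t)=\sum_{j\ge0}a_j^2\big(\xi'(t)/\xi'(q)\big)^j,
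\]
which is convex on $[0,q]$. We have $\Gamma(q)=F(q)=q$, and the left derivative at $q$ is
\[
\frac{\xi''(q)}{\xi'(q)}\sum_jja_j^2=\zeta(q)\E\sech^4Y_{\lambda_q}=F'(q).
\]
Moreover $F'(q)\le1$, since otherwise $\Psi$ would increase immediately to the right of $q$. Convexity now gives $\Gamma(t)\ge q-F'(q)(q-t)\ge t$. As $\alpha\ge\alpha_0=0$ on $[0,q)$, this contribution is nonnegative too. Together with \eqref{eq:RSbound}, this proves the lemma.
\end{proof}

For a closed interval $J\subset[0,1]$, define the local free energy
\[
\Lambda_{\bG}(\bsigma,J)=\frac1N\log\int\one\{R(\bsigma,\bsigma')\in J\}\,e^{\beta H_N(\bsigma';\bG)}\mu_0(\rmd\bsigma')-\frac{\beta^2}2\xi(1).
\]

\begin{proposition}\label{prop:FP}
Fix $\beta<\beta_c$, $\eps>0$, $\tau\in[0,1]$ and $J$. Under $\nu_{\rd}$, w.o.p.,
\begin{equation}\label{eq:FPupper}
\Lambda_{\bG_\tau}(\bsigma,J)\le\max_{q\in J}\big\{\Psi(q)-\tau\beta^2\xi(q)\big\}+\eps .
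\end{equation}
If $q>0$ is a peak in the interior of $J$, then also, w.o.p.,
\begin{equation}\label{eq:FPlower}
\Lambda_{\bG}(\bsigma,J)\ge\Psi(q)-\eps .
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:contig} we may work under $\nu_{\pl}$, and by symmetry we may take $\bsigma=\one$. Let $Z_N(h)$ be built from the Hamiltonian $\tilde H_N$ of \eqref{eq:planted}. On the band $\{|M-q|\le\delta\}$,
\begin{equation}\label{eq:band}
(1-\tau)\beta^2\xi(M)=(1-\tau)\beta^2\xi(q)+\lambda_q(M-q)+O(\delta),
\end{equation}
with a constant depending only on $\beta$ and $\xi$. So the integral of $e^{\beta H_N(\cdot;\bG_\tau)}$ over this band is at most
\[
Z_N(\lambda_q)\exp\big(N[(1-\tau)\beta^2\xi(q)-q\lambda_q+O(\delta)]\big).
\]
Cover $J$ by finitely many such bands with centers in $J$ and $\delta$ small. Then \eqref{eq:RSbound}, \eqref{eq:identity} and concentration give \eqref{eq:FPupper}.

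For the lower bound, let $q$ be a peak and $h=\lambda_q$. We have $\partial_h\RS(h,q)=F(q)=q$, and $\partial_h^2\RS\le1$ everywhere. Hence $\mathsf P(h\pm\delta)\le\RS(h,q)\pm\delta q+\delta^2/2$. The part of $Z_N(h)$ coming from $\{\pm(M-q)>\delta\}$ is thus, w.o.p., at most
\[
e^{-N\delta(\delta\pm q)}Z_N(h\pm\delta)\le\exp\big(N[\RS(h,q)-\delta^2/4]\big).
\]
By Lemma~\ref{lem:RS}, $Z_N(h)\ge\exp(N[\RS(h,q)-\delta^2/8])$ w.o.p. Consequently the band $\{|M-q|\le\delta\}$ carries at least half of $Z_N(h)$. Choose $\delta$ small, with $[q-\delta,q+\delta]\subset J$. Then \eqref{eq:band} with $\tau=0$ and \eqref{eq:identity} give \eqref{eq:FPlower}.
\end{proof}

We also need the description of $\beta_c$ in terms of $\Psi$. For pure models see \cite{Chen19}; here it follows quickly from the bounds above.

\begin{lemma}\label{lem:static}
If $\Psi_\beta\le0$ on $[0,1]$, then $\beta\le\beta_c$. If $\beta<\beta_c$, then $\Psi_\beta<0$ on $(0,1]$, and for every $\delta\in(0,1)$ there is $c>0$ such that, for large $N$,
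\begin{equation}\label{eq:overlap}
\E\mu_{\beta,\bG}^{\otimes2}(R\ge\delta)\le e^{-cN}.
\end{equation}
\end{lemma}
\begin{proof}
If $\Psi_\beta\le0$, then $0$ is a peak and Lemma~\ref{lem:RS} gives $\mathsf P(0)=\beta^2\xi(1)/2$.

Let $\beta<\beta_c$. If $\max\Psi_\beta>0$, a maximizer is a peak in $(0,1)$. By \eqref{eq:FPlower}, $Z_N$ then exceeds its mean by an exponential factor w.o.p., contradicting Markov's inequality. Thus $\Psi_\beta\le0$ for every $\beta<\beta_c$. If $\Psi_\beta(q)=0$ for some $q>0$, then $q$ is an interior maximizer, so $F_\beta(q)=q$ and
\[
\frac{\partial\Psi_\beta(q)}{\partial(\beta^2)}=\frac{\xi'(q)}2\big(F_\beta(q)-q\big)+\frac{\xi(q)}2>0 .
\]
This contradicts $\Psi_{\beta'}\le0$ for $\beta'\in(\beta,\beta_c)$. Finally,
\[
\mu\big(\{\bsigma':R(\bsigma,\bsigma')\ge\delta\}\big)=e^{N\Lambda_{\bG}(\bsigma,[\delta,1])}\,e^{N\beta^2\xi(1)/2}/Z_N ,
\]
so \eqref{eq:overlap} follows from \eqref{eq:FPupper} and the concentration of $\log Z_N$.
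\end{proof}

\section{Proof of Theorems~\ref{thm:pure} and~\ref{thm:mixed}: Shattering above $\beta_d$}\label{sec:shatter}

To turn a barrier into clusters, we use a variant of the random ball-carving procedure of Calinescu, Karloff and Rabani \cite{CKR}. It needs no condition on the ratio of the two radii. This matters because our barrier becomes thin as $\beta\downarrow\beta_d$.

\begin{lemma}\label{lem:carve}
Let $\mu$ be a probability measure of full support on a compact metric space. Let $0<r<r'$, $\eta\in(0,1)$, and
\[
T=\big\{x:\mu(B(x,r))\ge(1-\eta)\mu(B(x,r'))\big\}.
\]
There are finitely many sets $\cC_i\subset B(x_i,r)$, at mutual distances at least $r'-r$, with $\mu(\bigcup_i\cC_i)\ge(1-\eta)\mu(T)$.
\end{lemma}
\begin{proof}
Draw $x_1,x_2,\dots$ independently from $\mu$ and put
\[
\cC_i=B(x_i,r)\setminus\bigcup_{j<i}B(x_j,r').
\]
If $j<i$, $x\in\cC_j$ and $y\in\cC_i$, then $d(x,y)\ge d(y,x_j)-d(x,x_j)>r'-r$. By compactness, only finitely many $\cC_i$ are nonempty. A point $x$ is covered exactly when the first $x_i$ to fall in $B(x,r')$ falls in $B(x,r)$. This has probability $\mu(B(x,r))/\mu(B(x,r'))$. The expected covered mass is therefore at least $(1-\eta)\mu(T)$, and some realization does at least as well.
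\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed} for $\beta>\beta_d$]
By \eqref{eq:above} there is an interval $[a,b]\subset(0,1)$ on which $F(q)>q$. Fix any such interval, and set
\begin{equation}\label{eq:params}
r=\frac{1-b}2,\qquad r'=\frac{1-a}2,\qquad q_*\in\operatorname*{argmax}_{[b,1]}\Psi .
\end{equation}
By \eqref{eq:Psiprime}, $\Psi'>0$ on $[a,b]$ and $\Psi'(1)<0$. So $q_*$ is a peak in $(b,1)$, and $\Delta=\Psi(q_*)-\Psi(b)>0$. Proposition~\ref{prop:FP} shows that under $\nu_{\rd}$, w.o.p.,
\[
\Lambda_{\bG}(\bsigma,[a,b])\le\Psi(b)+\Delta/3,\qquad\Lambda_{\bG}(\bsigma,[b,1])\ge\Psi(q_*)-\Delta/3 .
\]
On this event, $\mu(B(\bsigma,r')\setminus B(\bsigma,r))\le e^{-N\Delta/3}\mu(B(\bsigma,r))$. Lemma~\ref{lem:carve} with $\eta=e^{-N\Delta/3}$ now provides clusters satisfying conditions 1, 2 and 4, with $s=r'-r=(b-a)/2$. They can be chosen measurably, since there are finitely many possible families.

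For condition 3, let $\cC\subset B(\bx,r)$ be nonempty and let $\bmm$ be the mean of $\mu(\cdot\mid\cC)$. Then $\langle\bmm,\bx\rangle\ge bN$, so $\|\bmm\|^2\ge b^2N$. Two independent samples from $\mu(\cdot\mid\cC)$ thus have mean overlap at least $b^2$. Their overlap is then at least $b^2/2$ with probability at least $b^2/2$. Hence
\[
\max_i\mu(\cC_i)^2\le2b^{-2}\mu^{\otimes2}(R\ge b^2/2),
\]
and \eqref{eq:overlap} gives condition 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pure}, given Theorem~\ref{thm:mixed}]
Since $F_\beta(q)\le\beta^2pq^{p-1}$ and $p\ge3$, there is $q_0>0$ such that $F_\beta(q)<q$ for all $q\in(0,q_0]$ and $\beta\le\beta_d+1$. By compactness, the infimum in \eqref{eq:betad} is attained, say at $q_d\in(q_0,1)$. By \eqref{eq:above}, $F_{\beta_d}(q)\le q$ for all $q$. Thus $\Psi_{\beta_d}<0$ on $[q_0,1]$. This persists for $\beta$ slightly above $\beta_d$, while $\Psi_\beta\le0$ on $[0,q_0]$. Lemma~\ref{lem:static} gives $\beta_d<\beta_c$, and (b) is then part of Theorem~\ref{thm:mixed}.

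For (a), let $\lambda=\beta_d^2pq_d^{p-1}$. The graph of $F_{\beta_d}$ is tangent to the diagonal at $q_d$, which means $(p-1)\lambda\phi'(\lambda)=q_d$. The Gaussian Poincar\'e inequality, which is strict for non-affine functions, gives
\[
q_d(1-q_d)=\operatorname{Var}(\tanh Y_\lambda)<\lambda\E\sech^4Y_\lambda=\frac{q_d}{p-1}.
\]
So $1-q_d<1/(p-1)$, and in particular $q_d>1/2$. Take $b=q_d$ and $a=q_d(\beta_d/\beta)^{2/(p-1)}$. Then $F_\beta(a)=q_d$ and $F_\beta$ is strictly increasing, so $F_\beta(q)>q$ on $[a,b]$. Theorem~\ref{thm:mixed} yields (a).

For (c), choose $\delta>0$ with $(1+\eps)^2(1-\delta)>1+\delta$, and $p_0$ with $p_0^{-\delta}\le\delta/3$. Take $a=1-\delta/p$ and $b=1-p^{-1-\delta}$. Then $\lambda_a\ge\beta^2p(1-\delta)>2(1+\delta)\log p$, so $F_\beta(a)>b$ by \eqref{eq:phi}. Again $F_\beta(q)>q$ on $[a,b]$, and $(b-a)/2\ge\delta/(3p)$.
\end{proof}

\begin{remark}\label{rmk:bottleneck}
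The definition in \cite{AMS} also asks for a bottleneck around each cluster. This is easily arranged. The $s/3$-neighborhoods $\cC_i^+$ of the clusters are disjoint, so $\E\sum_i\mu(\cC_i^+\setminus\cC_i)\le e^{-cN}$. Deleting every cluster with $\mu(\cC_i^+\setminus\cC_i)>e^{-cN/2}\mu(\cC_i)$ therefore loses expected mass at most $e^{-cN/2}$.
\end{remark}

\section{Proof of Theorem~\ref{thm:dyn}: Decorrelation and absence of shattering}\label{sec:dyn}

The Glauber semigroup $P_t$ is self-adjoint on $L^2(\mu)$. Its Dirichlet form is the following sum over the edges of the cube:
\[
\cE_\mu(f)=\sum_{\{x,x'\}}c_\mu(x,x')\big(f(x)-f(x')\big)^2,\qquad c_\mu(x,x')=\frac{\mu(x)\mu(x')}{\mu(x)+\mu(x')}.
\]
The conductance $c_\mu$ is increasing and $1$-homogeneous in $(\mu(x),\mu(x'))$. The conductances in any one coordinate direction sum to at most $1$.

The idea behind \eqref{eq:dynupper} is as follows. Decoupling finitely many spins changes the conductances by factors of order one, so a function that varies slowly under the dynamics still does so afterwards. Such a function can predict the decoupled spins only through the part of their cavity fields that is frozen in time. This leads to an inequality $q\le F(q)$ for the long-time overlap.

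\begin{proof}[Proof of \eqref{eq:dynupper}]
Replacing $\xi$ by $\beta^2\xi$, we assume $\beta=1$.

\medskip\noindent\emph{Step 1: the long-time overlap.}
Removing spins perturbs the mixture, so we let it depend on $N$. A sequence $(\xi_N)$ of mixtures of degree at most $P$ is \emph{admissible} if its coefficients converge to those of $\xi$. If the Hamiltonians of $\xi_N$ and $\xi$ are built from the same $\bG$, their difference has variance $o(N)$ at each point. By a union bound, its supremum norm is $o(N)$ in probability. Hence \eqref{eq:overlap} implies $\E\mu^{\otimes2}(R\ge\delta)\to0$ for all $\delta>0$ along any admissible sequence. The mean of $R$ under $\mu^{\otimes 2}$ is nonnegative, so along any such sequence
\begin{equation}\label{eq:Rzero}
\E\mu^{\otimes2}(|R|)\to0 .
\end{equation}

For $k\ge1$, expanding $R(\bsigma_0,\bsigma_t)^k$ writes its expectation as an average of terms $\E\mu(fP_tf)$, with $f$ a product of spins. This expectation is therefore nonnegative and nonincreasing in $t$. If $\chi$ is the product of the last $k$ spins, symmetry between sites gives
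\begin{equation}\label{eq:moment}
\E R(\bsigma_0,\bsigma_t)^k=\E\mu(\chi P_t\chi)+O(k^2/N).
\end{equation}
With suprema taken over admissible sequences, define
\[
m_k=\lim_{t\to\infty}\sup_{(\xi_N)}\limsup_{N\to\infty}\E R(\bsigma_0,\bsigma_t)^k,\qquad q^\sharp=\sup_{k\ge1}m_k^{1/k}\in[0,1].
\]
For even $k$ and $\delta>0$ we have $(|R|-q^\sharp)_+\le\delta+R^k/(q^\sharp+\delta)^k$. Letting $t\to\infty$, then $k\to\infty$, then $\delta\to0$, we get
\begin{equation}\label{eq:omega}
\omega(t):=\sup_{(\xi_N)}\limsup_{N\to\infty}\E\big(|R(\bsigma_0,\bsigma_t)|-q^\sharp\big)_+\xrightarrow[t\to\infty]{}0 .
\end{equation}
We will prove that $m_k\le F(q^\sharp)^k$ for all $k$. Then $q^\sharp\le F(q^\sharp)$. Since $F(1)<1$, this forces $q^\sharp\le\bar q$, and \eqref{eq:omega} gives \eqref{eq:dynupper}.

Fix $k$ and an admissible sequence. Below, $N$ is large and the constants $C$ depend only on $k$, $P$ and $\xi$.

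\medskip\noindent\emph{Step 2: removing $k$ spins.}
Let $n=N-k$ and write $\bsigma=(\brho,\by)\in\Sigma_n\times\Sigma_k$. Sort the monomials of $H_N$ according to whether zero, one, or at least two of their indices exceed $n$:
\[
H_N(\brho,\by)=H'(\brho)+\sum_{j=1}^ky_jV_j(\brho)+U(\brho,\by).
\]
The Gaussian processes $H',V_1,\dots,V_k,U$ are independent. The first is an $n$-spin Hamiltonian with mixture $\hat\xi_n(x)=\frac Nn\xi_N(\frac nNx)$, and $(\hat\xi_n)$ is admissible. Each $V_j$ is a polynomial on $\R^n$ with $\E V_j(\bx)V_j(\bx')=\hat\xi_n'(\langle\bx,\bx'\rangle/n)$. Finally, $\E U(\bsigma)^2\le C/N$.

Let $\mu'$ and $P'_t$ be the Gibbs measure and the Glauber semigroup of $H'$. Put
\[
\mu^\circ=\mu'\otimes\mathrm{Unif}(\Sigma_k),\qquad w=e^{\sum_jy_jV_j},\qquad S=\log w+U,\qquad D=\mu^\circ(e^S),
\]
so that $\mu=e^S\mu^\circ/D$. Let $\kappa=e^{k\xi'(1)/2}$. Then $\E\mu^\circ(w)\to\kappa$, and by \eqref{eq:Rzero} for $\mu'$,
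\[
\E\mu^\circ(w)^2=e^{k\hat\xi_n'(1)}\,\E(\mu^\circ)^{\otimes2}\big(e^{\langle\by,\by'\rangle\hat\xi_n'(R(\brho,\brho'))}\big)\to\kappa^2 .
\]
Here and below, overlaps in $\Sigma_n$ are normalized by $n$. Using also the bound on $U$, we obtain
\begin{equation}\label{eq:D}
\E\mu^\circ(|e^S-w|)\to0,\qquad\E|D-\kappa|\to0 .
\end{equation}

\medskip\noindent\emph{Step 3: slow functions remain slow.}
Fix $T\ge2$ and $t\ge1$, and let $\psi=P_T\chi$. Then $|\psi|\le1$ and $\cE_\mu(\psi)\le\sup_{x\ge0}xe^{-2Tx}\le1/T$. Let $K$ be the kernel that moves $\brho$ by $P'_t$ and resamples $\by$ uniformly. Given the disorder, draw $X\sim\mu^\circ$ and $X'\sim K(X,\cdot)$. We claim that
\begin{equation}\label{eq:slow}
\E\big(\psi(X)-\psi(X')\big)^2\le\frac{Ct}{\log^2T}.
\end{equation}
For $A>0$, let $\theta=(1-|S|/A)_+$ and $f=\theta\psi$. On any edge,
\[
|f(x)-f(x')|\le\min\{\theta(x),\theta(x')\}\,|\psi(x)-\psi(x')|+|S(x)-S(x')|/A .
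\]
When the minimum is positive, $S\ge-A$ at both endpoints, so $c_{\mu^\circ}\le De^Ac_\mu$ on that edge. Therefore
\[
\cE_{\mu^\circ}(f)\le2De^A/T+2\cE_{\mu^\circ}(S)/A^2 .
\]
The process $S$ is independent of $\mu^\circ$. Its increments have variance at most $C/N$ in the first $n$ directions and at most $C$ in the last $k$. Thus $\E\cE_{\mu^\circ}(S)\le C$. Likewise $\E\mu^\circ((f-\psi)^2)\le\E\mu^\circ(S^2)/A^2\le C/A^2$.

Next, the Glauber generator of $\mu^\circ$ has eigenvalues $-(x+j)$, where $-x$ is an eigenvalue of the generator of $\mu'$ and $j\in\{0,\dots,k\}$. The corresponding eigenvalue of $K$ is $e^{-tx}\one\{j=0\}\ge1-t(x+j)$. Hence
\[
\E\big(f(X)-f(X')\big)^2=2\E\mu^\circ\big(f(I-K)f\big)\le2t\E\cE_{\mu^\circ}(f).
\]
Altogether, the left side of \eqref{eq:slow} is at most $Ct(e^A/T+A^{-2})$. Taking $A=\frac12\log T$ proves the claim.

\medskip\noindent\emph{Step 4: reduction to the cavity fields.}
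Since $\mu(\psi^2)=\mu(\chi P_{2T}\chi)\le\mu(\chi P_T\chi)$, we have $\mu(\chi P_T\chi)\le\mu(2\chi\psi-\psi^2)$. Multiply by $D$, take expectations, and use \eqref{eq:D}:
\[
\kappa\E\mu(\chi P_T\chi)\le\E\big[w(X')\big(2\chi(X')\psi(X')-\psi(X')^2\big)\big]+o_N(1).
\]
By \eqref{eq:slow} and $\E w(X')^2\le C$, replacing $\psi(X')$ by $\psi(X)$ costs at most $C\sqrt t/\log T$. After this replacement, averaging over $X'$ gives
\[
2\psi\,K(\chi w)-\psi^2Kw\le\frac{(K(\chi w))^2}{Kw},
\]
evaluated at $X$. For a probability measure $\pi$ on $\Sigma_n$, define
\[
\mathcal J(\pi)=\E_V\frac{\pi\big(\prod_j\sinh V_j\big)^2}{\pi\big(\prod_j\cosh V_j\big)} .
\]
Let $\brho\sim\mu'$ and $\pi_{\brho}=P'_t(\brho,\cdot)$. This random measure is independent of $(V_j)$, so we have shown that
\begin{equation}\label{eq:toJ}
\kappa\E\mu(\chi P_T\chi)\le\E\mathcal J(\pi_{\brho})+\frac{C\sqrt t}{\log T}+o_N(1).
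\end{equation}

\medskip\noindent\emph{Step 5: estimating $\mathcal J$.}
Let $\pi$ have mean $\bmm$ and covariance matrix $\bm\Gamma$. Set $Q(\pi)=\|\bmm\|^2/n$ and $e(\pi)=\|\bm\Gamma\|_F/n\le1$. Then
\begin{equation}\label{eq:conc}
\pi^{\otimes2}\big((R-Q)^2\big)=\frac{\|\bm\Gamma\|_F^2+2\langle\bmm,\bm\Gamma\bmm\rangle}{n^2}\le3e(\pi),\qquad\pi\big((R(\cdot,\bmm)-Q)^2\big)\le e(\pi).
\end{equation}
For $\by\in\Sigma_k$ we compare
\[
A_{\by}=\pi\big(e^{\sum_jy_jV_j}\big)\qquad\text{and}\qquad B_{\by}=\exp\Big(\sum_jy_jV_j(\bmm)+\frac k2\big(\hat\xi_n'(1)-\hat\xi_n'(Q)\big)\Big).
\]
With $g=e^{k\hat\xi_n'}$, Gaussian integration and \eqref{eq:conc} give
\[
\E_V(A_{\by}-B_{\by})^2=g(1)\Big[\pi^{\otimes2}(g(R))-2\pi\big(g(R(\cdot,\bmm))\big)+g(Q)\Big]\le Ce(\pi)^{1/2}.
\]
The ratio defining $\mathcal J(\pi)$ is $x^2/z$, where $x$ and $z$ are the averages over $\by$ of $\chi A_{\by}$ and $A_{\by}$. The function $x^2/z$ is convex and Lipschitz on the cone $|x|\le z$. Replacing $A_{\by}$ by $B_{\by}$ therefore costs at most $Ce(\pi)^{1/4}$. The resulting expectation factorizes over $j$, and by \eqref{eq:phi} it equals $e^{k\hat\xi_n'(1)/2}\phi(\hat\xi_n'(Q))^k$. Thus, uniformly in $\pi$,
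\begin{equation}\label{eq:Jpure}
\mathcal J(\pi)\le\kappa F(Q(\pi))^k+Ce(\pi)^{1/4}+o_N(1).
\end{equation}

To make $e(\pi)$ small we use the pinning argument of \cite{Mon,RT}. Conditioning on coordinate $i$ lowers the expected variance of coordinate $j$ by at least $\Gamma_{ij}^2$. On average over $i$, it therefore lowers $\operatorname{Tr}\bm\Gamma/n$ by at least $e(\pi)^2$. This quantity starts at no more than $1$. By iterating, for any integer $\ell\ge1$ we find at most $\ell$ coordinates such that conditioning on them gives a decomposition
\[
\pi=\sum_vp_v\pi_v\quad\text{with at most $2^\ell$ terms},\qquad\sum_vp_v\,e(\pi_v)^2\le1/\ell .
\]
By Jensen's inequality, $(Q(\pi_v)-q^\sharp)_+\le x_v:=\pi_v^{\otimes2}((R-q^\sharp)_+)\le1$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_vp_vx_v\Big)^2\le2^\ell\sum_vp_v^2x_v\le2^\ell\pi^{\otimes2}\big((R-q^\sharp)_+\big).
\]
Now $\mathcal J$ is convex, and $F^k$ is increasing and Lipschitz. Applying \eqref{eq:Jpure} to each $\pi_v$ gives
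\begin{equation}\label{eq:J}
\mathcal J(\pi)\le\kappa F(q^\sharp)^k+C\ell^{-1/8}+C2^{\ell/2}\Big(\pi^{\otimes2}\big((R-q^\sharp)_+\big)\Big)^{1/2}+o_N(1).
\end{equation}

\medskip\noindent\emph{Step 6: conclusion.}
By reversibility, two conditionally independent samples from $\pi_{\brho}$ have the joint law of the stationary dynamics of $\mu'$ at times $0$ and $2t$. Since $(\hat\xi_n)$ is admissible, \eqref{eq:omega} applies to this pair. Combine \eqref{eq:moment}, \eqref{eq:toJ} and \eqref{eq:J}. Letting $N\to\infty$, taking the supremum over admissible sequences, and letting $T\to\infty$, we find
\[
m_k\le F(q^\sharp)^k+C\ell^{-1/8}+C2^{\ell/2}\omega(2t)^{1/2}.
\]
Finally let $t\to\infty$ and then $\ell\to\infty$.
\end{proof}

The remaining assertions all follow from the fact that separated clusters trap the dynamics.

\begin{lemma}\label{lem:trap}
Suppose that $\bG$-measurable sets $\cC_i$ satisfy conditions 1 and 2 with $r<1/2$, and that $\E\mu(\bigcup_i\cC_i)\ge1-\delta_N$. Then there is $c=c(s)>0$ such that, for all $t>0$,
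\[
C_N(2t)^{1/2}\ge1-2r-4(1+t/s)(\delta_N+e^{-cN}).
\]
\end{lemma}
\begin{proof}
Divide $[0,t]$ into $\lceil2t/s\rceil$ intervals of length at most $s/2$. The number of updates in one interval is Poisson with mean at most $sN/2$, so it is less than $sN$ except with probability $e^{-cN}$. At each endpoint the process lies in a cluster, except with probability $\delta_N$. Hence $\bsigma_0$ and $\bsigma_t$ lie in the same cluster, except with probability $\eta=2(1+t/s)(\delta_N+e^{-cN})$.

Let $\bx(\bsigma)=\bx_i$ for $\bsigma\in\cC_i$, and $\bx(\bsigma)=\one$ outside the clusters. By the Cauchy--Schwarz inequality and reversibility,
\[
1-2r-2\eta\le\E R(\bx(\bsigma_0),\bsigma_t)\le\Big(\frac1N\E\big\|\E[\bsigma_t\mid\bsigma_0,\bG]\big\|^2\Big)^{1/2}=C_N(2t)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[End of the proofs of Theorems~\ref{thm:mixed} and~\ref{thm:dyn}]
If $F(b)>b$, then $F(q)>q$ on some interval $[a,b]$. Apply Lemma~\ref{lem:trap} to the clusters of Section~\ref{sec:shatter}, for which $1-2r=b$ and $\delta_N$ is exponentially small. This gives $\liminf_NC_N(e^{cN})\ge b^2$ for small $c>0$.

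If $\beta<\beta_d$, then $\bar q=0$, so $\limsup_NC_N(2t)\to0$ as $t\to\infty$ by \eqref{eq:dynupper}. Lemma~\ref{lem:trap} then rules out conditions 1 and 2 with $r<1/2$, $s>0$ and $\delta_N\to0$.

Finally, suppose the model is shattered at $\beta=\beta_d<\beta_c$. There is a constant $C$ such that $\max|H_N|\le CN$ w.o.p., and on this event $\mu_{\beta',\bG}\le e^{2C|\beta-\beta'|N}\mu_{\beta,\bG}$. So the same clusters satisfy conditions 1, 2 and 4 at some $\beta'<\beta_d$. This contradicts the previous paragraph.
\end{proof}

\section{Proof of Theorem~\ref{thm:rare}: The exceptional set}\label{sec:rare}

Perturbing the disorder lowers the local free energy of a typical point. No nearby point can then be typical for the perturbed disorder, whereas the output of a Lipschitz algorithm moves only a little.

Let $a,b,r,r',q_*$ be as in \eqref{eq:params}. Fix $\tau\in(0,1)$ with $2\tau L^2\le r'-r$, and put $\Lambda_*=\Psi(q_*)-\tau\beta^2\xi(a)/2$. Since $\max_{[a,1]}\Psi=\Psi(q_*)$, Proposition~\ref{prop:FP} gives $c>0$ such that
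\[
\nu_{\rd}\big(\Lambda_{\bG}(\bsigma,[b,1])<\Lambda_*\big)\le e^{-2cN},\qquad\nu_{\rd}\big(\Lambda_{\bG_\tau}(\bsigma,[a,1])\ge\Lambda_*\big)\le e^{-2cN}.
\]
Let $T(\bG)$ be the set of $\bsigma\in\Sigma_N$ for which
\begin{equation}\label{eq:typical}
\Lambda_{\bG}(\bsigma,[b,1])\ge\Lambda_*\qquad\text{and}\qquad\P\big(\Lambda_{\bG_\tau}(\bsigma,[a,1])\ge\Lambda_*\,\big|\,\bG\big)\le e^{-cN},
\end{equation}
and let $E(\bG)=\Sigma_N\setminus T(\bG)$. By Markov's inequality, $\E\mu(E(\bG))\le2e^{-cN}$.

Let $\mA$ be $L$-Lipschitz and let $\mathcal S=\{\bG:\mA(\bG)\in T(\bG)\}$. Suppose that $\bG,\bG_\tau\in\mathcal S$ and that $\|\mA(\bG)-\mA(\bG_\tau)\|\le2\sqrt{(r'-r)N}$. The two outputs are then within distance $r'-r$ for $d$, so $B(\mA(\bG_\tau),r)\subset B(\mA(\bG),r')$. Hence
\[
\Lambda_{\bG_\tau}(\mA(\bG),[a,1])\ge\Lambda_{\bG_\tau}(\mA(\bG_\tau),[b,1])\ge\Lambda_* .
\]
By the second condition in \eqref{eq:typical}, applied to $\mA(\bG)$, this situation has probability at most $e^{-cN}$.

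Expanding each coordinate of $\mA$ in Hermite polynomials and using $1-(1-\tau)^j\le j\tau$, we get
\[
\E\|\mA(\bG)-\mA(\bG_\tau)\|^2\le2\tau\sum_{i=1}^N\E\|\nabla\mA_i\|^2\le2\tau L^2N\le(r'-r)N .
\]
The norm on the left is a $2L$-Lipschitz function of $(\bG,\bG')$. It therefore exceeds $2\sqrt{(r'-r)N}$ with probability at most $e^{-(r'-r)N/(8L^2)}$. Finally, the Hermite expansion of $\one_{\mathcal S}$ shows that the events $\{\bG\in\mathcal S\}$ and $\{\bG_\tau\in\mathcal S\}$ are nonnegatively correlated. Thus
\[
\P(\bG\in\mathcal S)^2\le\P(\bG\in\mathcal S,\ \bG_\tau\in\mathcal S)\le e^{-cN}+e^{-(r'-r)N/(8L^2)},
\]
which proves the theorem after decreasing $c$.\qed

\section{The spherical case}\label{sec:sphere}

Now let $\mu_0$ be the uniform measure on the sphere of radius $\sqrt N$, with the metric $d=\pi^{-1}\arccos R$. Define shattering and the static threshold $\beta_c^{\sph}$ as before. The predicted dynamical threshold \cite{CHS,AMS} is
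\[
\beta_d^{\sph}=\inf_{q\in(0,1)}\sqrt{\frac q{(1-q)\xi'(q)}},\qquad\text{which equals }\sqrt{\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}}\text{ for }\xi(x)=x^p .
\]

\begin{theorem}\label{thm:sphere}
For every mixture $\xi$, the spherical model is shattered at all $\beta\in(\beta_d^{\sph},\beta_c^{\sph})$.
\end{theorem}
\begin{proof}
Replace \eqref{eq:Psi} by
\[
\Psi(q)=\tfrac12\big(\beta^2\xi(q)+q+\log(1-q)\big),\qquad\text{so that}\qquad\Psi'(q)=\tfrac12(\lambda_q-h_q),\quad h_q=\frac q{1-q}.
\]
A peak is now a zero $q$ of $\Psi'$ such that $\Psi\le\Psi(q)$ on $[q,1)$. For $\beta>\beta_d^{\sph}$, we have $\Psi'>0$ on some interval $[a,b]\subset(0,1)$.

The Crisanti--Sommers formula \cite{TalS,Chen13} states that $\mathsf P(h)=\inf_\alpha\cP_h(\alpha)$, where $\alpha$ ranges over distribution functions equal to $1$ near $1$, and
\[
\cP_h(\alpha)=\frac12\int_0^1\Big[(\lambda_t+h^2)\alpha(t)+\frac1{\hat\alpha(t)}-\frac1{1-t}\Big]\rmd t,\qquad\hat\alpha(t)=\int_t^1\alpha .
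\]
Its value at $\alpha_0=\one_{[q,1]}$ is
\[
\RS(h,q)=\tfrac12\Big[\beta^2(\xi(1)-\xi(q))+h^2(1-q)+\frac q{1-q}+\log(1-q)\Big].
\]
Identity \eqref{eq:identity} holds with $h_q$ in place of $\lambda_q$. Also $\partial_h\RS(h_q,q)=q$ and $\partial_h^2\RS\le1$.

We check the analogue of Lemma~\ref{lem:RS}. Let $q$ be a peak and $h=h_q$. Convexity of $x\mapsto1/x$ and Fubini's theorem give
\[
\cP_h(\alpha)-\RS(h,q)\ge\frac12\int_0^1(\alpha-\alpha_0)f\,\rmd t,\qquad f(t)=\lambda_t+h^2-\int_0^t\frac{\rmd v}{(1-\max\{v,q\})^2}.
\]
On $[q,1)$ we have $f=2\Psi'$, so this range contributes a nonnegative amount as before. On $[0,q]$ the function $f$ is convex, with $f(q)=0$ and $f'(q)=2\Psi''(q)\le0$. Hence $f\ge0$ there, and $\mathsf P(h_q)=\RS(h_q,q)$.

The proof of Proposition~\ref{prop:FP} now applies with the fields $h_q$, for $q$ in compact subsets of $[0,1)$. The remaining cap $\{M\ge1-\delta\}$ has $\mu_0$-measure at most $(2\delta)^{N/2}e^{o(N)}$. By Markov's inequality under $\nu_{\pl}$, its local free energy is w.o.p.\ at most $\beta^2\xi(1)+\frac12\log(2\delta)+1$, which tends to $-\infty$ as $\delta\to0$. So the proposition holds for every interval $J$ of positive length. Lemma~\ref{lem:static} follows as before, since $\Psi_\beta(q)$ is strictly increasing in $\beta$ for $q\in(0,1)$.

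Finally, run the argument of Section~\ref{sec:shatter} with $r=\pi^{-1}\arccos b<1/2$ and $r'=\pi^{-1}\arccos a$. For measurability, note that the mass covered by a finite sequence of centers is continuous in the centers. At a cost of $e^{-N}$ in coverage, they can therefore be taken from a fixed countable dense set.
\end{proof}

Together with Remark~\ref{rmk:bottleneck}, this gives a shattering decomposition in the sense of \cite{AMS} on the whole interval where one is expected there, for every $p\ge3$. The cavity argument of Section~\ref{sec:dyn} uses the product structure of the cube, and we do not prove the converse on the sphere.

\end{document}
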